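# The three-well hull is not semialgebraic: nucleation and relaxation of tetragonal variants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the macroscopic stress-free deformations of a crystal with three tetragonal variants, that is, the quasiconvex hull of the cubic-to-tetragonal wells in nonlinear elasticity. For every tetragonal ratio $\eta>1$ we prove that, at distance $\theta$ from a well, the hull has thickness between $\theta^2|\log\theta|$ and $\theta^2|\log\theta|^{355}$, up to constants. Hence it cannot be described by finitely many polynomial or real-analytic inequalities. It is strictly smaller than the polyconvex hull, and laminates of bounded order do not exhaust it. The upper bound rests on a Gauss law satisfied by the inverse deformation. Subsequently, we compute the limit of the hull as $\eta\to1$, at the first scale at which all five of its dimensions are visible.

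## 1 Introduction

A cubic crystal which undergoes a tetragonal transformation can stretch along any one of three axes. Fine mixtures of the three variants store no elastic energy. In the theory of Ball and James [2], the average deformation gradients of these mixtures form the quasiconvex hull $K^{qc}$ of a set $K$ of three energy wells. The determination of $K^{qc}$, known as the three-well problem, has remained open since that work, see [1, 19].

The hull is known for two compatible wells of equal determinant [2], for several wells with a common axis [4], and for nematic elastomers [10]. In each case the minors of the deformation gradient give an outer bound, the polyconvex hull, and laminates of finite order attain it. The answer is therefore a finite list of polynomial inequalities.

For three tetragonal wells, Dolzmann and Kirchheim [11] proved that the hull has nonempty interior among the matrices with the given determinant; see [7] for the resulting exact solutions. Peigney [22] computed outer bounds by polyconvexification and inner bounds by lamination. To our knowledge, it was not known whether the polyconvex hull is exact, or whether laminates of some finite order suffice. Outer bounds cannot be inferred from laminates alone, since rank-one convexity does not imply quasiconvexity even for frame-indifferent functions [6].

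The main contribution of this paper is to show that the three-well problem has no solution of the kind described above. For every $\eta>1$, the hull has a logarithmic singularity at each well (Theorem 1). It is neither semialgebraic nor subanalytic (Theorem 2), and both questions have a negative answer (Corollary 1).

We take the language of Frank tensors from the analysis of nematic bilayers by Cesana and León Baldelli [5], with which our argument shares two features. The first is to treat an average of Frank tensors as an available state, realised by twinning at a finer scale. The tetragonal variants are the Frank states whose director is a cube axis, and we iterate this relaxation about $|\log\theta|$ times. The second is to attach to a texture an electrostatic potential, through a Gauss law whose dielectric coefficient is affine in the order tensor. In [5] the electric field is applied from outside. Here the components of the inverse deformation are themselves such potentials. This forces two minority variants to cross wherever both are present, a fact which the minors do not detect.

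In the second part we complement these results with an explicit formula. In the geometrically linear theory the hull is a triangle [3]. We compute its five-dimensional nonlinear counterpart in the limit $\eta\to1$ (Theorem 3).

We do not obtain an exact formula at fixed $\eta$, and we do not decide whether the rank-one convex and quasiconvex hulls coincide. For $\eta<1$ we prove the statement on laminates and Theorem 3, but not Theorem 2.

The paper is organised as follows. Section 2 introduces the wells and their hulls. Section 3 treats the hull near a well, and Section 4 treats small transformation strains. The laminate construction for Section 3 is postponed to the Appendix.

### 1.1 Notation

Greek indices take the values $1,2$, and there is no summation convention. We identify $\mathbb R^2$ with the span of $e_1,e_2$ in $\mathbb R^3$. The mean of a periodic function is $\langle f\rangle$, its average on a ball $B$ is $(f)_B$, and periodic sets are measured within one cell. We write
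$$Mf(x)=\sup_{r>0}\,(|f|)_{B_r(x)},\qquad f^\sharp(x)=\sup_{r>0}\,\inf_{s\in\mathbb R}\,(|f-s|)_{B_r(x)} .$$
Positive constants $c,C$ may change from line to line. They depend only on $\eta$, except in Section 4, where they are independent of $\eta$.

## 2 Setting of the problem

**Order tensors and wells.** Let $\eta>0$, $\eta\neq1$, be the ratio of the tetragonal lattice parameters. To the Frank tensor $Q_i=e_i\otimes e_i-\frac13I$ we associate the stretch $U_i=I+(\eta-1)e_i\otimes e_i$. Up to a dilation, the wells are
$$K=SO(3)U_1\cup SO(3)U_2\cup SO(3)U_3 .$$

**Hulls.** The hulls $K^{rc}\subset K^{qc}\subset K^{pc}$ consist of the matrices $F$ such that $f(F)\le\max_Kf$ for all rank-one convex, quasiconvex or polyconvex $f$, respectively. Set $K^{(0)}=K$, and obtain $K^{(k+1)}$ by adding all rank-one segments with endpoints in $K^{(k)}$. The lamination hull $K^{lc}=\bigcup_kK^{(k)}$ is contained in $K^{rc}$. All these sets lie in $\{\det F=\eta\}$ and are invariant under rotations on the left.

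We use the following characterisation [19, Chapter 4]. If $F\in K^{qc}$, there are smooth, uniformly Lipschitz maps $u_l$, with $u_l(x)-Fx$ periodic on $\mathbb Z^3$, such that
$$\langle\operatorname{dist}(\nabla u_l,K)\rangle\to0. \tag{1}$$

**Twins.** We say that a metric $G$ *has order $k$* if $G=F^TF$ with $F\in K^{(k)}$. The solution of the two-well problem [2] shows that, for $\{i,j,l\}=\{1,2,3\}$, a positive definite $G$ has order 2 whenever
$$\det G=\eta^2,\qquad Ge_l=e_l,\qquad G_{ii}+G_{jj}+2|G_{ij}|\le1+\eta^2. \tag{2}$$
We also need the classical twinning relation, in the following form.

**Lemma 1.** *Let $G,G'$ have order $k$, with $G'-G=m\otimes n+n\otimes m$ and $n\ne0$. Let $\kappa\ge0$ solve*
$$\kappa+\tfrac14\kappa^2\,n\cdot G^{-1}n=m\cdot G^{-1}m .$$
*Then $(1-t)G+tG'-t(1-t)\kappa\,n\otimes n$ has order $k+1$ for every $t\in[0,1]$.*

*Proof.* Write $[p,q]=p\cdot G^{-1}q$. Equality of the determinants reads $(1+[m,n])^2-[m,m][n,n]=1$. Set $\kappa=2[m,n]/[n,n]$ and $p=m-\frac\kappa2n$. Then $[p,n]=0$ and $[p,p]=\kappa$, so $\kappa$ is the number in the statement. If $G=F^TF$ with $\det F=\eta$, the matrices $F+t\,F^{-T}p\otimes n$ have determinant $\eta$ and the stated metrics. At $t=0$ and $t=1$ they belong to $K^{(k)}$. ∎

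### 2.1 Scaling regimes

In the *nucleation* regime, $\eta>1$ is fixed and $|F-U_3|\le\theta\ll1$. Variants 1 and 2 are then dilute in variant 3. Twins with variant 3 produce, to first order, four of the five volume-preserving strains. The missing one is the shear $(F^TF)_{12}$. For a set $Z$ of matrices we accordingly define the thickness
$$\tau_Z(\theta)=\sup\{|Fe_1\cdot Fe_2|:\ F\in Z,\ |F-U_3|\le\theta\}.$$
In the *relaxation* regime, the volume fractions are arbitrary and $\eta\to1$.

## 3 Nucleation

Throughout this section $\eta>1$, unless stated otherwise.

### 3.1 Gauss law and preliminary estimates

For $A\in SO(3)U_i$ set $E_\alpha=A^{-T}e_\alpha$ and $D_\alpha=Ae_\alpha$. Then $E_1\cdot E_2=0$ and
$$D_\alpha=\Big(1+(\eta^2-1)\big((Q_i)_{\alpha\alpha}+\tfrac13\big)\Big)E_\alpha .$$
In the deformed configuration of a stress-free microstructure, $E_\alpha$ is curl-free and $D_\alpha$ is divergence-free. We regard them as an electric field and a dielectric displacement, with polarisation $P_\alpha=D_\alpha-E_\alpha$. The next result makes this precise without assuming that the maps in (1) are invertible.

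**Proposition 1 (Gauss law).** *Let $F\in K^{qc}$ and $0<\delta<\frac12$. There exist a Lipschitz map $\phi=(\phi_1,\phi_2):\mathbb R^3\to\mathbb R^2$ and vector fields $P_1,P_2$, with $\nabla\phi$ and $P_\alpha$ periodic on $F\mathbb Z^3$, such that the following hold with $E_\alpha=e_\alpha-\nabla\phi_\alpha$:*
$$\Delta\phi_\alpha=\operatorname{div}P_\alpha, \tag{3}$$
$$|k_1E_1+k_2E_2|+\frac1{2\eta}\big(k_1^2|P_1|+k_2^2|P_2|\big)\le1\quad\text{a.e., for all unit }k\in\mathbb R^2, \tag{4}$$
$$|\langle E_\alpha\rangle-F^{-T}e_\alpha|\le C\delta,\qquad\langle|E_1\cdot E_2|\rangle\le C\delta. \tag{5}$$

*Proof.* Let $\mathcal K$ be the compact set of quadruples $(E_1,E_2,D_1,D_2)$ generated by $A\in K$. On $\mathcal K$, let $\chi_\alpha$ equal 1 on variant $\alpha$ and 0 otherwise. Then
$$|k_1E_1+k_2E_2|^2=1-(1-\eta^{-2})(k_1^2\chi_1+k_2^2\chi_2),\qquad|P_\alpha|=(\eta-\eta^{-1})\chi_\alpha .$$
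Thus (4) holds on $\mathcal K$. Its left-hand side is a seminorm in $(E,D)$, so (4) also holds on the convex hull of $\mathcal K$.

**Change of configuration.** Fix a small $\epsilon>0$. Take $u=u_l$ in (1) such that $\operatorname{dist}(\nabla u,K)\le\epsilon$ outside a periodic set $\Sigma$ of measure at most $\epsilon$. Regard $u$ as a map of degree one from $\mathbb R^3/\mathbb Z^3$ onto $\mathbb R^3/F\mathbb Z^3$.

Let $E_\alpha$ and $D_\alpha$ be the push-forwards under $u$ of the measures $(\operatorname{cof}\nabla u)e_\alpha\,dx$ and $\eta\,\partial_\alpha u\,dx$. For periodic test functions we have
$$\nabla\psi(u)\cdot\partial_\alpha u=\partial_\alpha(\psi\circ u),\qquad(\operatorname{cof}\nabla u)^T(\operatorname{curl}\Psi)(u)=\operatorname{curl}\big(\nabla u^T\Psi(u)\big).$$
Hence $\operatorname{div}D_\alpha=0$ and $\operatorname{curl}E_\alpha=0$. Moreover $\langle E_\alpha\rangle=\eta^{-1}(\operatorname{cof}F)e_\alpha=F^{-T}e_\alpha$.

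Let $\nu(y)$ be the number of preimages of $y$ outside $\Sigma$. The area formula gives $\int\nu\le\eta+C\epsilon$. The set $\{\nu=0\}$ lies in $u(\Sigma)$, so its measure is at most $C\epsilon$. Therefore $\int|\nu-1|\le C\epsilon$.

The contribution of $\Sigma$ to $(E,D)$ has mass at most $C\epsilon$. The rest has a density within $C\epsilon+C|\nu-1|$ of $\mathcal K$. After mollification at a small scale, we may thus assume that $E,D$ are smooth and that $d=\operatorname{dist}((E,D),\mathcal K)$ satisfies $\langle d\rangle\le C\epsilon$.

**Truncation.** This step is in the spirit of [20]. Choose $\epsilon$ so small that the closed set $\Gamma=\{Md\le\delta^4\}$ has complement of measure at most $\delta$. For $|z|<1$ set $\Phi_z(x)=x+\delta\operatorname{dist}(x,\Gamma)z$. Replace $E_\alpha,D_\alpha$ by the averages over $z\in B_1$ of
$$\nabla\Phi_z^T\,E_\alpha\circ\Phi_z,\qquad(\operatorname{cof}\nabla\Phi_z)^T\,D_\alpha\circ\Phi_z .$$
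These pull-backs preserve the two differential constraints and the mean of $E_\alpha$. Almost everywhere on $\Gamma$ the fields are unchanged, and there $d\le\delta^4$.

If $x\notin\Gamma$, the average of $d$ on $B_{\delta\operatorname{dist}(x,\Gamma)}(x)$ is at most $8\delta$, by comparison with a ball centred at a nearest point of $\Gamma$. Since $|\nabla\Phi_z-I|\le\delta$, the new fields lie a.e. within $C\delta$ of the convex hull of $\mathcal K$.

Dividing them by $1+C\delta$ gives (4) and (5). Finally, $P_\alpha=D_\alpha-E_\alpha$ satisfies (3). ∎

For fields satisfying (3) and (4), we set
$$a=\partial_1\phi_1,\qquad b=\partial_2\phi_2,\qquad\sigma=\tfrac12(\partial_1\phi_2+\partial_2\phi_1),\qquad N=\begin{pmatrix}a&\sigma\\ \sigma&b\end{pmatrix},$$
$$j=ab-\partial_1\phi_2\,\partial_2\phi_1,\qquad h=ab+|\partial_1\phi_2|^2+|\partial_2\phi_1|^2 .$$
By (4), $\nabla\phi$ and $P_\alpha$ are bounded by $C$. For every unit $k\in\mathbb R^2$, the function $k\cdot x-k\cdot\phi(x)$ is 1-Lipschitz, and
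$$k\cdot Nk\ge\frac1{2\eta}\big(k_1^2|P_1|+k_2^2|P_2|\big). \tag{6}$$
In particular $N$ is positive semidefinite. Since $j=\det N+\frac14(\partial_1\phi_2-\partial_2\phi_1)^2$, we obtain
$$j\ge0,\qquad h\le2j+3\sigma^2. \tag{7}$$

Besides the Hardy–Littlewood maximal theorem, we use three known results.

- **Harnack inequality** [16, Theorem 8.20]. If $\beta\ge0$ is an $H^1_{loc}(\mathbb R^3)$ solution of $\operatorname{div}(\nabla\beta-\beta v)=0$, then $\sup_B\beta\le C\inf_B\beta$ on every ball $B$ of radius 2. The constant depends only on $\|v\|_\infty$.
- **Fefferman–Stein inequality** [14], in its periodic form. For bounded periodic $f$ and $1<q<\infty$, one has $\langle|f-\langle f\rangle|^q\rangle\le C_q\langle(f^\sharp)^q\rangle$.
- **Exponential estimate** [21]. If $\mathcal T$ is a Calderón–Zygmund operator and $f$ is bounded and supported in a cube $W$, then $|\{x\in W:|\mathcal Tf|>tMf\}|\le Ce^{-ct}|W|$ for all $t>0$.

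The constants are uniform over our lattices, because $F$ ranges in a compact set of invertible matrices.

### 3.2 Thickness of the hull

The following is the main estimate of the paper.

**Theorem 1.** *Let $\eta>1$. For all sufficiently small $\theta>0$,*
$$c\,\theta^2|\log\theta|\le\tau_{K^{lc}}(\theta)\le\tau_{K^{qc}}(\theta)\le C\,\theta^2|\log\theta|^{355}.$$

*Proof.* Combine Propositions 2 and 3 below. ∎

We have not tried to optimise the exponent 355. Any finite value has the same consequences.

### 3.3 Proof of the bounds

We first bound the product of the local amounts of the two minority variants. The estimate is related to Müller's theorem on nearly diagonal gradients [18]. Its pointwise form comes from the Gauss law.

**Lemma 2 (Crossing).** *Assume (3) and (4), and set $\mathcal M(x)=\sup_{r>0}(a)_{B_r(x)}(b)_{B_r(x)}$. Then $\mathcal M\le C\,Mh$ everywhere.*

*Proof.* Conditions (3) and (4) are invariant under translations and under the rescaling $\phi\mapsto\phi(r\,\cdot)/r$, $P\mapsto P(r\,\cdot)$. We may therefore work at the origin and assume that $\bar a=(a)_{B_1}$ and $\bar b=(b)_{B_1}$ satisfy $\bar a\bar b\ge\frac12\mathcal M(0)>0$. By symmetry, assume $\bar b\le\bar a$.

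For $L\ge1$ we have $(a)_{B_L}\ge L^{-3}\bar a$ and $(a)_{B_L}(b)_{B_L}\le2\bar a\bar b$. Hence
$$\int_{B_L}b\le CL^6\,\bar b. \tag{8}$$

**Averages along lines.** Define
$$\beta(x)=\int_{\mathbb R}e^{-|t|}b(x+te_2)\,dt=\int_{\mathbb R}\operatorname{sgn}(t)e^{-|t|}\phi_2(x+te_2)\,dt .$$
This function is nonnegative and Lipschitz. By (3) and (6),
$$\Delta\beta=\operatorname{div}V,\qquad V=\int_{\mathbb R}\operatorname{sgn}(t)e^{-|t|}P_2(\cdot+te_2)\,dt,\qquad|V|\le2\eta\beta .$$
Thus the Harnack inequality applies to $\beta$. Together with (8) and $\int_{B_2}\beta\ge c\bar b$, it yields
$$\beta(x)\le C(1+|x|)^6\,\bar b\quad\text{on }\mathbb R^3,\qquad\beta\ge c\bar b\quad\text{on }B_1. \tag{9}$$

For $x\in B_1$ and $l\in\mathbb Z$ we have
$$\int_l^{l+1}b(x+te_2)\,dt\le e\,\beta(x+le_2)\le C(1+|l|)^6\bar b .$$
The tails of the integral defining $\beta$ are therefore small compared with $\bar b$. So there is $t_0$, depending only on $\eta$, such that
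$$\int_{-t_0}^{t_0}b(x+te_2)\,dt\ge c\bar b\qquad\text{for }x\in B_1. \tag{10}$$

**Translations.** Let $\zeta(x)=e^{-|x|}$, and set
$$J(t)=\int\zeta(x)\,a(x)\,b(x+te_2)\,dx,\qquad\psi_t(x)=\phi_2(x+te_2)-\phi_2(x)=\int_0^tb(x+se_2)\,ds .$$
Integrating the planar Jacobian of $(\phi_1,\psi_t)$ by parts against $\zeta$, we find
$$J(t)=J(0)+\int\zeta\,\partial_2\phi_1\,\partial_1\psi_t+\int\psi_t\,\partial_1\zeta\,\partial_2\phi_1-\int\psi_t\,\partial_2\zeta\,a .$$

Let $h_0=Mh(0)$ and $|t|\le t_0$. Then $\int\zeta\,h(\cdot+te_2)\le Ch_0$, so the first two terms are at most $Ch_0$. Since $|\psi_t|\le e^{t_0}\beta$, the third is at most $C\bar b\sqrt{h_0}$, by (9) and the Cauchy–Schwarz inequality. The last is at most $|\int_0^tJ(s)\,ds|$, because $a,b\ge0$ and $|\nabla\zeta|\le\zeta$.

Gronwall's lemma and (10) now give
$$c\,\bar a\bar b\le\int_{-t_0}^{t_0}J(t)\,dt\le C\big(h_0+\bar b\sqrt{h_0}\big).$$
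As $\bar b\le\sqrt{\bar a\bar b}$, we conclude that $\bar a\bar b\le Ch_0$. ∎

The mean of $j$ is known, since $j$ is a null Lagrangian. In view of (7), it remains to control $\sigma$.

**Lemma 3 (Oscillation of the shear).** *Assume (3) and (4). Then $\sigma^\sharp\le C(Mj)^{1/36}$ everywhere.*

*Proof.* By scaling and the boundedness of $\sigma$, it suffices to prove the following. If $Mj(0)\le\epsilon^{36}$ with $0<\epsilon\le\frac12$, then $\sigma$ is within $C\epsilon$ of a constant in $L^1(B_1)$. Set $R=\epsilon^{-1}$ and $L=\epsilon^{-8}$.

**The image of $B_R$ is thin.** Let $\rho\ge0$ be the inradius of the convex hull of $\phi(\overline B_R)\subset\mathbb R^2$, and let $p_0$ be an incentre. Take a unit $k\in\mathbb R^2$, a point $x=Lk+se_3$ with $|s|<1$, and $y\in\overline B_R$. The 1-Lipschitz property gives
$$k\cdot\phi(x)-k\cdot\phi(y)\ge k\cdot(x-y)-|x-y|\ge-4R^2/L=-4\epsilon^6 .$$
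Maximising over $y$, we obtain $k\cdot(\phi(x)-p)>0$ whenever $|p-p_0|<\rho-4\epsilon^6$.

By Brouwer's theorem, every such $p$ is attained by $\phi$ on the horizontal disc of radius $L$ at height $s$. We apply the area formula on these discs and integrate in $s$. Since $j\ge0$,
$$(\rho-4\epsilon^6)_+^2\le\int_{B_{2L}}j\le C\epsilon^{12}.$$

A planar convex set has width at most three times its inradius. Hence, for some unit $k$, the oscillation of $k\cdot\phi$ on $B_R$ is at most $C\epsilon^6$. Integration along lines parallel to $k$ gives
$$\int_{B_R}k\cdot Nk\le CR^2\epsilon^6=C\epsilon^4. \tag{11}$$

**The case $|k_1k_2|\le\epsilon$.** Expand the bounded, positive semidefinite matrix $N$ in the basis $k,k^\perp$. This gives $|\sigma|\le C|k_1k_2|+C(k\cdot Nk)^{1/2}$. By (11), $\int_{B_1}|\sigma|\le C\epsilon$.

**The case $|k_1k_2|>\epsilon$.** By (6) and (11), $\int_{B_R}|P_\alpha|^2\le C\epsilon^2$. Let $\tilde\phi$ be harmonic in $B_R$ and equal to $\phi$ on $\partial B_R$. Then (3) gives $\|\nabla\phi-\nabla\tilde\phi\|_{L^2(B_R)}\le C\epsilon$. The oscillation of $\tilde\phi$ is at most $CR$, so $|\nabla^2\tilde\phi|\le C/R=C\epsilon$ on $B_1$. The claim follows. ∎

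**Proposition 2 (Upper bound inequality).** *If $F\in K^{qc}$ and $|F-U_3|\le\theta$, with $\theta$ small, then $|Fe_1\cdot Fe_2|\le C\theta^2|\log\theta|^{355}$.*

*Proof.* Set $\Lambda=|\log\theta|$ and apply Proposition 1 with $\delta=\theta^2$. Then $|\langle\nabla\phi\rangle|\le C\theta$. Since $j$ is a minor of $\nabla\phi$, we have $\langle j\rangle\le C\theta^2$.

We combine Lemma 3, the Fefferman–Stein inequality and $0\le j\le C$ to get
$$\langle|\sigma|^{72}\rangle\le C\langle(Mj)^2\rangle+C\theta^{72}\le C\theta^2. \tag{12}$$
We also record that, by the weak $(1,1)$ inequality,
$$\langle Mf\rangle\le C\Lambda\langle f\rangle+\theta^2\qquad\text{whenever }0\le f\le C. \tag{13}$$

**The product of the maximal functions.** Fix $r_0$ such that balls of radius $6r_0$ embed in the torus. On balls of radius at least $r_0$, the averages of $a$ and $b$ are at most $C_1\theta$. We claim that
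$$|\{Ma>\lambda,\ Mb>\mu\}|\le\frac{C\langle\mathcal M\rangle}{\lambda\mu}\qquad\text{for }\lambda,\mu\ge C_1\theta. \tag{14}$$

For $x$ in this set, choose radii $r_a(x),r_b(x)<r_0$ on which the two averages exceed $\lambda$ and $\mu$. By symmetry it suffices to consider the points with $r_a\le r_b$. Vitali's lemma selects disjoint balls $B^i$ among the $B_{r_b(x)}(x)$ such that $O=\bigcup_i5B^i$ contains all of them.

The points under consideration lie in $\{M(a1_O)>\lambda\}$. Their measure is thus at most $C\lambda^{-1}\sum_i\int_{5B^i}a$. On $B^i$ we have $\mathcal M\ge c\mu\,(a)_{5B^i}$, as one sees by using a ball of six times the radius. Summing over $i$ proves (14).

We integrate (14) in $\lambda$ and $\mu$, using (13) where one of the levels is below $C_1\theta$. By Lemma 2, (13) and (7),
$$\langle(Ma+\theta)(Mb+\theta)\rangle\le C\Lambda^2\langle\mathcal M\rangle+C\Lambda\theta^2\le C\Lambda^3\big(\theta^2+\langle\sigma^2\rangle\big). \tag{15}$$

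**The product of the fields.** Let $W$ be a cube of bounded size containing the unit neighbourhood of a period cell. Let $w_\alpha$ be the Newtonian solution of $\Delta w_\alpha=\operatorname{div}(1_WP_\alpha)$. By (6), $\langle|P_\alpha|\rangle\le C\theta$.

The gradients of the Euclidean and periodic Green functions are locally integrable. Hence $w_\alpha$ and, up to a constant, $\phi_\alpha$ are bounded by $C\theta$ in $L^1(W)$. Their difference is harmonic in $W$, so $|\nabla\phi_\alpha-\nabla w_\alpha|\le C\theta$ on the cell.

Apply the exponential estimate to $\nabla w_\alpha$ with $t=C\Lambda$, and use (6). Outside a set of measure $C\theta^2$ we obtain
$$|\nabla\phi_1|\le C\Lambda(Ma+\theta),\qquad|\nabla\phi_2|\le C\Lambda(Mb+\theta).$$
Now $2\sigma=\nabla\phi_1\cdot\nabla\phi_2-E_1\cdot E_2$, and $\nabla\phi$ is bounded. From (5) and (15),
$$\langle|\sigma|\rangle\le C\Lambda^5\big(\theta^2+\langle\sigma^2\rangle\big).$$

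**Conclusion.** For every $\lambda>0$ we have $\sigma^2\le\lambda|\sigma|+\lambda^{-70}|\sigma|^{72}$. Choose $\lambda=c\Lambda^{-5}$, absorb the first term and use (12). This gives $\langle|\sigma|\rangle\le C\Lambda^{355}\theta^2$.

Let $G=F^TF$. By (5),
$$(G^{-1})_{12}=\langle E_1\rangle\cdot\langle E_2\rangle+O(\theta^2)=-2\langle\sigma\rangle+O(\theta^2).$$
Expanding the inverse around $U_3^2$ gives $(G^{-1})_{12}=-G_{12}+O(\theta^2)$, and the result follows. ∎

**Proposition 3 (Lower bound inequality).** *For every small $\theta>0$ there is $F\in K^{lc}$ with $|F-U_3|\le\theta$ and $Fe_1\cdot Fe_2\ge c\theta^2|\log\theta|$.*

The strategy is to halve the amount of variant 1 repeatedly, by laminating with mixtures of variants 2 and 3. Each step increases the shear per unit amount of variant 1 by a fixed quantity. This is a staircase laminate of the type introduced by Faraco [13] and used for Korn's inequality in $L^1$ in [8]. The proof is given in the Appendix.

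### 3.4 Physical implications

A set is *semialgebraic* if it is a finite Boolean combination of polynomial inequalities. The larger class of *subanalytic* sets allows, locally, real-analytic inequalities and projections of relatively compact sets so defined.

We use two properties of bounded subanalytic subsets of Euclidean space [12]. The class is stable under products, intersections, differences and projections. A positive bounded function on $(0,\theta_0)$ with subanalytic graph is asymptotic, as $\theta\to0$, to $c\theta^p$ for some $c>0$ and $p\in\mathbb Q$.

**Theorem 2.** *Let $\eta>1$. No set $Z$ with $K^{lc}\subset Z\subset K^{qc}$ is subanalytic. In particular, none of $K^{lc}$, $K^{rc}$ and $K^{qc}$ is semialgebraic.*

*Proof.* If $Z$ were subanalytic, the graph of $\tau_Z$ on $(0,\theta_0)$ would be subanalytic too. Then $\tau_Z(\theta)\sim c\theta^p$. The lower bound in Theorem 1 forces $p<2$, and the upper bound forces $p\ge2$. ∎

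**Corollary 1.**

1. *For every $\eta>1$, $K^{qc}\neq K^{pc}$.*
2. *For every $\eta\ne1$ and every $k$, $K^{(k)}\neq K^{(k+1)}$. In particular $K^{(k)}\ne K^{qc}$.*

*Proof.* A matrix lies in $K^{pc}$ exactly when its vector of minors is a convex combination of those of 20 points of $K$. By the Tarski–Seidenberg theorem, $K^{pc}$ is semialgebraic, and so is each $K^{(k)}$. If $K^{(k)}=K^{(k+1)}$, then $K^{lc}=K^{(k)}$. Theorem 2 therefore gives both claims for $\eta>1$.

The map $F\mapsto F^{-T}$ sends the wells with ratio $\eta$ onto those with ratio $1/\eta$. It also sends rank-one segments of constant determinant to rank-one segments. This gives the second claim for $\eta<1$. ∎

**Remark 1.** The set $K^{qc}$ is the zero set of the quasiconvex envelope of $\operatorname{dist}^2(\cdot,K)$, see [19]. For $\eta>1$, this relaxed energy is therefore not semialgebraic. By contrast, when the director is free to take all orientations, the soft deformations are described by two bounds on the principal stretches [10].

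## 4 Relaxation

We now write $\eta^2=1+\varepsilon$ and let $\varepsilon\to0$, with either sign. As with the rescaled strains of [5], the components of $G=F^TF$ require different scalings:
$$G_{ii}=1+\varepsilon\vartheta_i,\qquad G_{ij}=\varepsilon^2s_{ij}\quad(i<j).$$

**Theorem 3.** *As $\varepsilon\to0$, the sets of parameters $(\vartheta,s)\in\mathbb R^6$ corresponding to $K^{(4)}$ and to $K^{qc}$ both converge, in the Hausdorff distance, to*
$$\mathcal B=\Big\{\vartheta_i\ge0,\quad\vartheta_1+\vartheta_2+\vartheta_3=1,\quad|s_{ij}|\le\tfrac12\vartheta_i\vartheta_j\Big\}.$$

*Proof.* **Outer bound.** We use the Fourier method, as in [17]. Let $F\in K^{qc}$. Its singular values are at most $\max(1,\eta)$ and their product is $\eta$. After a rotation, $|F-I|\le C|\varepsilon|$.

Choose $u$ in (1) with $\|\operatorname{dist}(\nabla u,K)\|_{L^4}\le|\varepsilon|^3$. The rigidity estimate of [15], in the $L^p$ form of [9], states that
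$$\min_{R\in SO(3)}\|\nabla u-R\|_{L^4}\le C\|\operatorname{dist}(\nabla u,SO(3))\|_{L^4}.$$
Hence $H=(\nabla u-F)/\varepsilon$ is bounded in $L^4$.

Let $\chi=e_i\otimes e_i$ where the $i$-th well is nearest to $\nabla u$. Then $\nabla u^T\nabla u=I+\varepsilon\chi+O(\varepsilon^3)$ in $L^2$. Separating the mean from the oscillation, we find
$$G+\varepsilon^2\langle H^TH\rangle=I+\varepsilon\langle\chi\rangle+O(\varepsilon^3),\qquad H+H^T=\chi-\langle\chi\rangle+O(\varepsilon)\ \text{ in }L^2 .$$
Consequently, up to errors $O(\varepsilon)$,
$$\vartheta_i=\langle\chi_{ii}\rangle,\qquad s_{12}=-\langle(H^TH)_{12}\rangle,\qquad\vartheta_1\vartheta_2=-4\langle H_{11}H_{22}\rangle. \tag{16}$$

Let $\Pi A$ collect the trace and the off-diagonal entries of $A+A^T$, so that $\|\Pi H\|_{L^2}\le C|\varepsilon|$. The rank-one matrices in the kernel of $\Pi$ are the multiples of $(e_i\pm e_j)\otimes(e_i\mp e_j)$, with $i\ne j$. On each of them, both forms
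$$q_\pm(A)=\pm(A^TA)_{12}-2A_{11}A_{22}$$
are nonnegative. By compactness, for every $\delta>0$ there is $C_\delta$ such that $q_\pm(A)\ge-\delta|A|^2-C_\delta|\Pi A|^2$ for all rank-one $A$.

Plancherel's identity then gives $\langle q_\pm(H)\rangle\ge-C\delta-CC_\delta\varepsilon^2$. With (16), this yields $|s_{12}|\le\frac12\vartheta_1\vartheta_2+o(1)$, uniformly in $F$. The other pairs of indices are treated in the same way.

**Inner bound.** It suffices to approximate a point of $\mathcal B$ at which all inequalities are strict. Set $t=\vartheta_2/(\vartheta_1+\vartheta_2)$.

For a metric as in (2) with $G_{33}=1+\varepsilon w$ and $G_{\alpha3}=\varepsilon^2s$, the inequality in (2) reads $2|s|\le w(1-w)+O(\varepsilon)$. We may therefore choose two metrics of order 2:

- $G'$, built on variants 1 and 3, with $w=\vartheta_3$ and $s=s_{13}/(1-t)$;
- $G''$, built on variants 2 and 3, with any $w$ near $\vartheta_3$ and $s=s_{23}/t$.

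Then
$$(G''-G')/\varepsilon=\operatorname{diag}(\vartheta_3-1,\ 1-w,\ w-\vartheta_3)+O(\varepsilon).$$
By continuity, the middle eigenvalue vanishes for some $w=\vartheta_3+O(\varepsilon)$. For this value,
$$G''-G'=\tfrac12\varepsilon(1-\vartheta_3)\,(n^+\otimes n^-+n^-\otimes n^+),\qquad n^\pm=e_2\pm e_1+O(\varepsilon).$$

Apply Lemma 1 with each of the two normals. We obtain the metrics of order 3
$$G^\pm=(1-t)G'+tG''-t(1-t)\kappa^\pm\,n^\pm\otimes n^\pm,\qquad\kappa^\pm=\tfrac12\varepsilon^2(1-\vartheta_3)^2+O(\varepsilon^3).$$
Up to $O(\varepsilon)$, they have the prescribed $\vartheta$, $s_{13}$ and $s_{23}$, and they have $s_{12}=\mp\frac12\vartheta_1\vartheta_2$.

Like a difference of Frank tensors, $G^+-G^-$ has the form $p\otimes p-q\otimes q$. It therefore equals $m\otimes n+n\otimes m$ with $|n|=1$ and $|m|\le C\varepsilon^2$. Lemma 1 applies once more, now with $\kappa=O(\varepsilon^4)$, and gives all intermediate values of $s_{12}$. ∎

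## References

[1] J. M. Ball, Some open problems in elasticity, in *Geometry, Mechanics, and Dynamics*, Springer, 2002.

[2] J. M. Ball, R. D. James, Proposed experimental tests of a theory of fine microstructure and the two-well problem, *Phil. Trans. R. Soc. A* 338 (1992).

[3] K. Bhattacharya, Comparison of the geometrically nonlinear and linear theories of martensitic transformation, *Contin. Mech. Thermodyn.* 5 (1993).

[4] K. Bhattacharya, G. Dolzmann, Relaxation of some multi-well problems, *Proc. Roy. Soc. Edinburgh A* 131 (2001).

[5] P. Cesana, A. A. León Baldelli, Gamma-convergence results for nematic elastomer bilayers: relaxation and actuation, arXiv:2012.14876.

[6] S. Conti, G. Dolzmann, P. Dondl, A frame-indifferent rank-one convex function in three dimensions which is not quasiconvex, arXiv:2610.31886.

[7] S. Conti, G. Dolzmann, B. Kirchheim, Existence of Lipschitz minimizers for the three-well problem in solid-solid phase transitions, *Ann. Inst. H. Poincaré C* 24 (2007).

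[8] S. Conti, D. Faraco, F. Maggi, A new approach to counterexamples to $L^1$ estimates, *Arch. Ration. Mech. Anal.* 175 (2005).

[9] S. Conti, B. Schweizer, Rigidity and Gamma convergence for solid-solid phase transitions with SO(2) invariance, *Comm. Pure Appl. Math.* 59 (2006).

[10] A. DeSimone, G. Dolzmann, Macroscopic response of nematic elastomers via relaxation of a class of SO(3)-invariant energies, *Arch. Ration. Mech. Anal.* 161 (2002).

[11] G. Dolzmann, B. Kirchheim, Liquid-like behavior of shape memory alloys, *C. R. Math. Acad. Sci. Paris* 336 (2003).

[12] L. van den Dries, C. Miller, Geometric categories and o-minimal structures, *Duke Math. J.* 84 (1996).

[13] D. Faraco, Milton's conjecture on the regularity of solutions to isotropic equations, *Ann. Inst. H. Poincaré C* 20 (2003).

[14] C. Fefferman, E. M. Stein, $H^p$ spaces of several variables, *Acta Math.* 129 (1972).

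[15] G. Friesecke, R. D. James, S. Müller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, *Comm. Pure Appl. Math.* 55 (2002).

[16] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[17] R. V. Kohn, The relaxation of a double-well energy, *Contin. Mech. Thermodyn.* 3 (1991).

[18] S. Müller, Rank-one convexity implies quasiconvexity on diagonal matrices, *Int. Math. Res. Not.* (1999).

[19] S. Müller, Variational models for microstructure and phase transitions, Lecture Notes in Math. 1713, Springer, 1999.

[20] S. Müller, A sharp version of Zhang's theorem on truncating sequences of gradients, *Trans. Amer. Math. Soc.* 351 (1999).

[21] C. Ortiz-Caraballo, C. Pérez, E. Rela, Exponential decay estimates for singular integral operators, *Math. Ann.* 357 (2013).

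[22] M. Peigney, On the energy-minimizing strains in martensitic microstructures, Part 1: Geometrically nonlinear theory, *J. Mech. Phys. Solids* 61 (2013).

## 5 Appendix

*Proof of Proposition 3.* We write a metric near $U_3^2$ as
$$G=\begin{pmatrix}1+X&T&R\\T&1+Y&S\\R&S&G_{33}\end{pmatrix},$$
where $G_{33}$ is determined by $\det G=\eta^2$. If $X=T=R=0$, the inequality in (2) reads
$$-(\eta^2-1)Y+2|S|+O(Y^2+S^2)\le0 .$$
Hence there is $c_0>0$ such that $G$ has order 2 whenever
$$X=T=R=0,\qquad0\le Y\le c_0,\qquad|S|\le c_0Y. \tag{17}$$

Set $z_0=\eta+3$ and $\ell=1+2z_0/c_0$. We shall fix a small $\delta=\delta(\eta)$ and then take $y>0$ much smaller than $\delta^2$. Until the last step, the constants do not depend on $\delta$.

**Initial state.** By (17) and its analogue for variants 1 and 3, the metrics
$$\operatorname{diag}\Big(1+\delta,\ 1,\ \frac{\eta^2}{1+\delta}\Big),\qquad\operatorname{diag}\Big(1,\ 1+\delta,\ \frac{\eta^2}{1+\delta}\Big)$$
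have order 2. Lemma 1 applies to them with $n=(1,-1,0)$, $m=-\frac\delta2(1,1,0)$ and $\kappa\le C\delta^2$. It gives
$$T=t(1-t)\kappa,\qquad X=(1-t)\delta-T,\qquad Y=t\delta-T,\qquad R=S=0 .$$
Choose $t\le2\ell y/\delta$ such that $Y=\ell y$. Then $\delta/2\le X\le\delta$ and $0\le T\le C\delta y$.

**One step.** Set $\rho=R/X$. Suppose that $G$ has finite order and that
$$\frac y\delta\le X\le\delta,\qquad|\rho|\le1,\qquad|Y-\ell y|\le y,\qquad|S|\le2z_0y,\qquad0\le T\le\frac y{2z_0}. \tag{18}$$
For $|z|\le z_0$ define
$$n=\Big(1,\ -\frac yX,\ z\Big),\qquad m=-\frac X2\Big(1,\ \frac{y+2T}X,\ 2\rho-z\Big),\qquad G'=G+m\otimes n+n\otimes m .$$
Then $X'=T'=R'=0$, and
$$Y'=Y+\frac{y(y+2T)}X,\qquad S'=S-y(z-\rho)-Tz,\qquad G'_{33}=G_{33}+X(z^2-2\rho z).$$

Since $G=U_3^2+O(X)$ and $G'-G=O(X)$, the matrix $G'$ is positive definite and
$$\det G'-\det G=X\big[(z-\rho)^2-\rho^2-\eta^2+O(\delta)\big].$$
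This expression is negative when $|z-\rho|=\frac12$ and positive when $|z-\rho|=\eta+2$. It therefore has a zero between these values on each side of $\rho$.

At both zeros $|S'-S|\le z_0y$. Since $|Tz|\le y/2$, we have $S'\le S$ at one of them and $S'\ge S$ at the other. Choose the zero for which $(S'-S)S\le0$. Then $|S'|\le\max(|S|,z_0y)$ and $(\ell-1)y\le Y'\le(\ell+2)y$. Thus $G'$ satisfies (17).

Apply Lemma 1 with $t=\frac12$. Here $cX^2\le\kappa\le CX^2$, and
$$G^+=\tfrac12(G+G')-\tfrac\kappa4\,n\otimes n$$
has finite order. Its entries satisfy
$$\frac X3\le X^+\le\frac X2,\qquad|\rho^+-\rho|\le CX,\qquad|Y^+-Y|\le\frac{Cy^2}X,$$
$$|S^+|\le\max(|S|,z_0y)+CXy,\qquad T^+=\frac T2+\frac{\kappa y}{4X}.$$
In particular,
$$\frac{T^+}{X^+}\ge\frac TX+cy. \tag{19}$$

**Iteration.** We repeat the step as long as $X\ge y/\delta$. Since $X$ decreases geometrically, the sums of $X$ and of $y/X$ over the steps performed are each at most $2\delta$. At every stage, therefore,
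$$|\rho|\le C\delta,\qquad|Y-\ell y|\le C\delta y,\qquad|S|\le(z_0+C\delta)y,\qquad0\le T\le C\delta y .$$
We now fix $\delta$ so small that these bounds imply the last four conditions in (18). This closes the induction.

The process stops after at least $c|\log y|$ steps, with $y/(3\delta)\le X<y/\delta$. By (19), the final metric has $T\ge cy^2|\log y|$. It also satisfies $|G-U_3^2|\le Cy$. Hence $F=\sqrt G$ belongs to $K^{lc}$ and $|F-U_3|\le Cy$. Taking $y=\theta/C$ completes the proof. ∎
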